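# Boltzmann–Grad limit for hard spheres in a harmonic trap or a magnetic field: failure of the Boltzmann equation and rigorous derivation of a nonlinear equation with memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Boltzmann–Grad limit of hard spheres confined by a harmonic potential, on Lanford's time scale, in any dimension $d\ge2$ and for any restitution coefficient $r\in(0,1]$. If the frequencies of the trap are incommensurate, the limit is the Boltzmann equation. If they are commensurate, as in the isotropic trap, recollisions survive in the limit. We show that the gas then obeys a closed nonlinear system with delay, and we prove existence and uniqueness for this system. For weak collisions and data out of equilibrium, its solution differs at order one from that of the Boltzmann equation. The same results hold for charged discs in a uniform magnetic field, which gives the interacting counterpart of the generalized Boltzmann equation known for the magnetic Lorentz gas.

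**Keywords:** Boltzmann–Grad limit; hard spheres; harmonic trap; magnetic field; recollisions; kinetic equations with memory.

## 1 Introduction

The Boltzmann equation rests on the hypothesis that two particles about to collide are independent. For a dilute gas in free flight this is justified by Lanford's theorem, whose core is that two particles which have met almost never meet again. When the gas is held by a trap or deflected by a magnetic field, the custom is to add the force to the transport term and to leave the collision term unchanged. We decide whether this is legitimate for harmonic traps and for a uniform magnetic field in the plane. For the isotropic trap and for the magnetic field it is not, and we derive the equation that replaces Boltzmann's.

Let $\Omega=\operatorname{diag}(\Omega_1,\dots,\Omega_d)$ with $\Omega_k>0$. Let $S_t$ be the flow of $\dot x=v$, $\dot v=-\Omega^2x$, and put $D=\partial_t+v\cdot\nabla_x-\Omega^2x\cdot\nabla_v$. The *refocusing time* is
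$$P=\inf\{\tau>0:\ \Omega_k\tau\in\pi\mathbb Z\text{ for all }k\}\in(0,\infty].$$
It is finite exactly when the frequencies are commensurate. In that case $S_P$ acts on $x$ and $v$ by the matrix $R=\cos(\Omega P)$, which is diagonal with entries $\pm1$.

A collision is described by $c=(x,v,v_*,\omega)$, with $\omega\in\mathbb S^{d-1}$ and $u=v-v_*$ satisfying $u\cdot\omega<0$. These data form a set $\Gamma$, with the measure $dc=|u\cdot\omega|\,dx\,dv\,dv_*\,d\omega$. We set
$$v'=v-\tfrac{1+r}2(u\cdot\omega)\omega,\qquad v_*'=v_*+\tfrac{1+r}2(u\cdot\omega)\omega,\qquad u'=v'-v'_*,\tag{1.1}$$
$$\mathcal Cc=(x,v',v_*',\tilde\omega),\qquad \tilde\omega=\omega-2\frac{(u'\cdot\omega)u'}{|u'|^2}.$$
The map $\mathcal C$ is a bijection of $\Gamma$. It multiplies $dc$ by $r^2$ and commutes with orthogonal transformations. For functions $F$ on $\Gamma$ and $h$ on $\mathbb R^{2d}$, write
$$F^+=r^{-2}F\circ\mathcal C^{-1},\qquad \langle F\rangle(x,v)=\iint F\,(u\cdot\omega)_-\,dv_*\,d\omega,\qquad h_*=h(x,v_*),\qquad \nu[h]=\langle h_*\rangle .$$
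The Boltzmann equation, with inverse mean free path $\alpha$, reads
$$Df=\alpha Q(f,f),\qquad Q(f,f)=\langle (ff_*)^+-ff_*\rangle.\tag{1.2}$$
The equation that we derive is
$$\begin{cases}Df=\alpha\langle F^+-F\rangle,\\[2pt] F=ff_*-gg_*+\sigma\sigma_*G,\\[2pt] Dg=-\alpha g\,\nu[f-g]+\alpha\sigma\langle(1-\sigma_*)G\rangle\qquad(t>P),\end{cases}\tag{1.3}$$
where, for $t\ge P$ and $z=(x,v)$,
$$G(t,c)=F^+(t-P,Rc),\qquad \sigma(t,z)=\exp\Big(-\alpha\int_0^P\nu[f](t-\tau,S_{-\tau}z)\,d\tau\Big).$$
It is completed by
$$f(0)=f_0,\qquad g=0\ \text{ and }\ G=0\ \text{ for }t<P,\qquad g(P,z)=\sigma(P,z)f_0(Rz).$$
Before time $P$, and for all times if $P=\infty$, it reduces to (1.2).

**State of the art on the derivation of the Boltzmann equation.** Lanford [Lan] derived the equation from elastic hard spheres for a fraction of the mean free time; see also [CIP, GST]. Deng, Hani and Ma [DHM] reached the whole lifespan of regular solutions, and this was extended to short-range potentials in [OAI, DJW]. In all these works recollisions disappear in the limit. Uchiyama [Uch] found that they persist, and invalidate the expected equation, for square particles with four admissible velocities.

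**Trapped and magnetized gases.** Equation (1.2) with an isotropic trap goes back to Boltzmann, who discovered its breathing solutions. It is the standard model for dilute trapped gases in experiments [LBCL], in physical theory [MGGT] and in analysis [CDH]. Its validity beyond the refocusing time has not been examined rigorously, as far as we know.

The closest earlier work concerns a single charge moving among *fixed* discs in a magnetic field. Bobylev, Maaø, Hansen and Hauge [BMHH] found that it obeys a linear equation with memory; see also [BHPH]. Nota, Saffirio and Simonella [NSS] proved this, and the diffusive limit is treated in [NNS]. Repeated collisions between two moving charges appear phenomenologically in the theory of electron fluids [AA]. We know of no derivation of a kinetic equation for the interacting gas, and of no earlier occurrence of (1.3).

**Formal derivation of the equation with memory.** Two particles that leave a collision with data $c$ are brought back together after time $P$, with data $R\mathcal Cc$, unless one of them is hit in between. The probability of not being hit is $\sigma$, and this explains the term $\sigma\sigma_*G$.

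Call a particle *dormant* if it has not collided during the last time $P$, and let $g$ be the density of such particles. Two dormant particles cannot collide, because they would have done so a time $P$ earlier. This explains the term $-gg_*$ and the loss term in the equation for $g$. A particle becomes dormant when it survives for a time $P$ while its last partner is hit, which gives the source term.

**The difficulties concerning the derivation.** The incoming two-particle density $F$ does not factorize, so recollisions have to be summed. For $r<1$, moreover, infinitely many collisions may occur in finite time [DV], and the flow does not preserve volume.

We follow the idea used by Dolmaire and Nota [DN] for the inelastic Lorentz gas, after [NV]. One transports test functions along the forward flow only, integrates out the obstacles that the trajectory does not touch, and identifies the limit through an adjoint equation. Here the obstacles are the other particles, so the probability of not being touched is itself an unknown. We show that it satisfies an exact Volterra equation, in which the memory appears as a condition of first contact.

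The decomposition into forward clusters and their parametrization by successive contacts are taken from [BGSS]; see also [MT, PSW]. The Volterra equation is a dynamical analogue of the Kirkwood–Salsburg equations. The iterations with loss of weight are classical [Lan, Uka].

**Plan of the paper.** Section 2 contains the model, the results and the strategy. Section 3 solves (1.3) and compares it with (1.2). Section 4 gives the derivation. Section 5 treats the microscopic flow, and the appendix contains the geometric arguments.

**Notations.** We put $\|z\|^2=|\Omega x|^2+|v|^2$. The flow $S_t$ preserves this norm and the Lebesgue measure. An *orbit* is a function $t\mapsto S_t\zeta$, identified with $\zeta\in\mathbb R^{2d}$. To *translate* a set of trajectories means to add the same orbit to all of them. If $P=\infty$, then $P\mathbb Z$ means $\{0\}$. Unless stated otherwise, constants $C$ depend only on $d$, $\Omega$ and the constants in (2.1).

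## 2 Model, main results and strategy

### 2.1 The model

**Definition 1 (Forward flow).** Spheres of diameter $\varepsilon$ follow orbits between contacts. An isolated pair in contact with $u\cdot\omega<0$, where $\omega=(x_i-x_j)/\varepsilon$ and $u=v_i-v_j$, collides according to (1.1). Singular events are treated as follows.

- Any other connected group of spheres in contact is withdrawn just after the contact.
- If contacts accumulate at a time $t_*$, the spheres involved in infinitely many of them are absent from $t_*$ on.

For $r=1$ these events classically have probability zero [Ale], though we do not use this fact. For every $r$ we shall prove that the withdrawn fraction vanishes in the limit.

Let $f_0$ be a continuous probability density such that
$$f_0(z)\le C_0e^{-\beta\|z\|^2}.\tag{2.1}$$

**Definition 2 (Boltzmann–Grad limit).** The initial configuration is a Poisson process of intensity $\mu f_0$, conditioned on $|x_i-x_j|>\varepsilon$ for all $i\ne j$. We let $\varepsilon\to0$ with $\mu\varepsilon^{d-1}=\alpha$ fixed. The empirical measure is $\pi_t^\varepsilon=\mu^{-1}\sum_i\delta_{z_i(t)}$, the sum running over the particles present at time $t$.

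### 2.2 Main results

**Definition 3 (Solution).** A solution of (1.3) on $[0,T]$ is a pair satisfying $0\le g\le f\le C'e^{-b\|z\|^2}$ for some $b,C'>0$, for which the equations hold after integration along almost every orbit. The function $F$ is defined from $f$ and $g$ by recursion over intervals of length $P$.

**Theorem 1 (Derivation of the equation with memory).** *There is $c_0=c_0(d,\Omega,C_0,\beta)>0$ such that the following holds for all $r\in(0,1]$, whenever $\alpha T\le c_0$. System (1.3) has a unique solution on $[0,T]$. For every $t\in[0,T]$ and every bounded continuous $\varphi$,*
$$\mathbb E\Big|\pi_t^\varepsilon(\varphi)-\int\varphi(z) f(t,z)\,dz\Big|^2\underset{\varepsilon\to0}{\longrightarrow}0 .$$
*The expected number of withdrawn particles is $o(\mu)$.*

The interval $[0,c_0/\alpha]$ contains arbitrarily many refocusing times when $\alpha$ is small. Let $f^{\rm B}$ be the solution of (1.2) with datum $f_0$ on this interval; it exists by Remark 2 below.

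**Theorem 2 (Failure of the Boltzmann equation).** *Suppose that $P<\infty$.*

*(i) For $t\le c_0/\alpha$ we have $\|f(t)-f_0\circ S_{-t}\|_{L^1}\le C\alpha$. The expected number of particles that have a contact before time $c_0/\alpha$ is at most $(C\alpha+o(1))\mu$.*

*(ii) Suppose either that $r<1$, or that $r=1$, $f_0$ is bounded below by a Gaussian, and $f_0(x,\cdot)$ is not Maxwellian for some $x$. Then there are $c_1\in(0,c_0]$ and $c_2>0$ such that, for all small $\alpha$,*
$$\|f(c_1/\alpha)-f^{\rm B}(c_1/\alpha)\|_{L^1}\ge c_2 .$$

Thus, on Lanford's time scale, the Boltzmann equation is valid for all data and all $\alpha$ if and only if the frequencies are incommensurate.

**Corollary 1 (Magnetic field).** *Let $d=2$ and let $J$ be the rotation by $\pi/2$. Suppose that the discs obey $\ddot x=2J\dot x$ between contacts, and that $f_0$ is a continuous probability density bounded by a Gaussian. Then Theorems 1 and 2 hold with $D=\partial_t+v\cdot\nabla_x+2Jv\cdot\nabla_v$, with $S_t$ the cyclotron flow, $P=\pi$ and $R=\mathrm{Id}$.*

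*Proof.* Use Larmor's change of variables $x=e^{Jt}y$, $v=e^{Jt}(w+Jy)$, which gives $\dot y=w$ and $\dot w=-y$. It preserves volume, distances and the normal relative velocity at contact. It therefore maps the particle system exactly onto the one in the trap $\Omega=\mathrm{Id}$, for which $P=\pi$ and $R=-\mathrm{Id}$.

At fixed $(t,x)$ the change of variables is a rotation followed by a shift of the velocities, so it commutes with $\mathcal C$ and $\langle\cdot\rangle$. Since $e^{J(t-\pi)}=-e^{Jt}$, the sign in $R$ disappears. ∎

**Remark 1.** The time restriction is Lanford's, so the memory terms are reached only when $\alpha P<c_0$. We do not obtain longer times or a rate of convergence.

### 2.3 Strategy of the proof

A *cluster* is a connected component of the graph of contacts during $[0,t]$. Its weight is the product of the initial densities of its particles and of the probability $p^\varepsilon_t$ that the rest of the gas does not touch it. The steps are the following.

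1. We define clusters of point particles and a limiting factor $p_t$, and prove that $p_t$ is multiplicative (Proposition 2).
2. We test against solutions of an adjoint equation to show that these clusters produce a solution of (1.3) (Proposition 3).
3. We prove the exact Volterra equation for $p_t^\varepsilon$ (Proposition 4).
4. We show that, for almost all parameters, the only encounters are those described in the introduction (Lemma 4). The microscopic series then converges term by term (Proposition 5).

## 3 Properties of the equation with memory

### 3.1 Uniqueness

**Proposition 1.** *System (1.3) has at most one solution on $[0,T]$.*

*Proof.* Constants here may depend on all the data. Let two solutions be bounded by $C'e^{-b\|z\|^2}$, and suppose that they agree up to time $t_0\in\{0,P,2P,\dots\}$. The map $\mathcal C^{-1}$ does not decrease $\|z\|^2+\|z_*\|^2$, where $z_*=(x,v_*)$. By recursion, $G\le Ce^{-b(\|z\|^2+\|z_*\|^2)}$. On $(t_0,t_0+P)$ the two solutions have the same $G$.

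For $a\in[b/4,b/2]$, let $\delta_a(t)$ be the essential supremum up to time $t$ of $e^{a\|z\|^2}(|f-\tilde f|+|g-\tilde g|)$. Then $|\sigma-\tilde\sigma|\le C(1+\|z\|)\delta_a$. Consequently $|F-\tilde F|$ and $|F^+-\tilde F^+|$ are bounded by $C\delta_ae^{-a(\|z\|^2+\|z_*\|^2)}$.

The right-hand sides in (1.3) therefore differ by at most $C(1+\|z\|)e^{-a\|z\|^2}\delta_a$. It follows that
$$\delta_{a-\eta}(t)\le C\eta^{-1/2}\int_{t_0}^t\delta_a(s)\,ds .$$
Iterating $m$ times with $\eta=b/(4m)$ gives $\delta_{b/4}\le C(C\sqrt m)^m/m!$, which tends to $0$. ∎

### 3.2 Series representation

A *family* $A$ is a finite list of paths $z_i(\cdot)$. Each path is right-continuous, has continuous position, and follows finitely many orbits in succession. We put
$$N(A)=\#A+\sup_s\sum_{i\in A}\|z_i(s)\|^2 .$$
A path is *dormant* at time $s$ if $s\ge P$ and it follows a single orbit during $[s-P,s]$.

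For a group $B$ of $n$ particles, define
$$Z=\frac1n\sum_i z_i(0),\qquad I=\sum_i\|z_i(0)-Z\|^2,\qquad E=I+n\|Z\|^2,\qquad f_0^\otimes(B)=\prod_i f_0(z_i(0)).$$
The collision law depends only on differences, so translations preserve the dynamics. This is the symmetry behind Kohn's theorem [Koh]. Collisions do not increase the energy. A group evolving alone therefore satisfies
$$\sum_i\|z_i(s)\|^2\le E,\qquad \sum_i\|z_i(s)-S_sZ\|^2\le I.\tag{3.1}$$

A *scheme* $\theta$ of size $n$ on $[0,t]$ consists of:

- times $0<s_1<\dots<s_{n-1}<t$;
- pairs $i_k<j_k$ in $\{1,\dots,n\}$, each joining two different components of the graph formed by the preceding pairs;
- vectors $(\omega_k,u_k)$ with $u_k\cdot\omega_k<0$.

We use the measure
$$d\theta=\frac{\alpha^{n-1}}{n!}\prod_{k}(u_k\cdot\omega_k)_-\,ds_k\,d\omega_k\,du_k,$$
summed over the pairs and over $n$. We discard the null set on which two of $0,s_1,\dots,s_{n-1}$ agree modulo $P$.

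A scheme defines a cluster of point particles as follows. Start from $n$ single orbits, each defined up to translation. At step $k$, translate the component of $j_k$, with its whole past, so that $z_{i_k}-z_{j_k}=(0,u_k)$ just before $s_k$. Then let the pair collide with normal $\omega_k$. We call this collision a *merger*, and say that $i_k$ and $j_k$ are *hit*. The only other collisions are given by the following rule.

> If two particles collide at time $s$ with data $c$, and neither is hit during $(s,s+P)$, they collide again at time $s+P$ with data $R\mathcal Cc$.

The last translation is fixed by prescribing $Z$. We call the result $B(\theta,Z)$. Put $\chi(\theta)=0$ if, at some merger, both particles were dormant just before it, and $\chi(\theta)=1$ otherwise. Define
$$w_t(dB)=\chi(\theta)f_0^\otimes(B)\,d\theta\,dZ .$$

For a family $A$, define a kernel by
$$\int\Phi(B)K_s(A,dB)=\alpha\int d\theta\sum_{i\in A,\,j\in B}\iint d\omega\,du\,(u\cdot\omega)_-\,\chi(\theta)\,\chi'\,f_0^\otimes(B)\,\Phi(B).\tag{3.2}$$
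Here $\theta$ is a scheme on $[0,s]$, and $B$ is placed so that $z_i(s)-z_j(s)=(0,u)$. The factor $\chi'$ is $0$ if $i$ and $j$ are both dormant at time $s$, and $1$ otherwise. Finally, put
$$(\mathcal Kq)_t(A)=\int_0^t\!\!\int q_s(A\cup B)\,K_s(A,dB)\,ds .$$
In the union $A\cup B$ the paths are merely listed together and do not interact.

**Lemma 1.** *Let $\lambda=\min(1,\beta/4)$ and $\alpha t\le c_0$, with $c_0$ small enough.*

*(a) The integral of $\chi e^{-\beta I/2}\,d\theta$ over schemes of size $n$ is at most $(C\alpha t)^{n-1}$. For $n\ge2$, the part where $s_1<P$ is at most $C\alpha P(C\alpha t)^{n-2}$.*

*(b) Clusters of size $n$ contribute at most $C2^{-n}$ to $\int e^{\lambda N}dw_t$, and at most $C2^{-n}\alpha N(A)$ to $\int e^{\lambda N(B)}K_t(A,dB)$.*

*(c) For all $k\geq 0$, $(\mathcal K^k1)_t(A)\le2^{-k}e^{\lambda N(A)}$.*

*Proof.* (a) Let $I_k$ be the sum of $I$ over the components after step $k$. Suppose that step $k$ joins components of sizes $n',n''$ and centres $Z',Z''$. Then
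$$I_k-I_{k-1}=\frac{n'n''}{n'+n''}\|Z'-Z''\|^2\ge\frac12|W|^2,$$
where $W$ is the velocity of the orbit $Z'-Z''$ at time $s_k$.

We have $u_k=W+y_{i_k}-y_{j_k}$, where $y_i$ is the velocity of $i$ relative to the centre of its component. The $y_i$ depend only on $s_k$ and the earlier steps, and $\sum|y_i|^2\le I_{k-1}$ by (3.1). For $b\in[\beta/4,\beta/2]$ this gives
$$\sum_{i_k,j_k}\iint|u_k|e^{-b(I_k-I_{k-1})}\,du_k\,d\omega_k\le C\big(n^2+n^{3/2}I_{k-1}^{1/2}\big)\le Cn^2e^{\beta I_{k-1}/(4n)} .$$
Apply this for $k=n-1,\dots,1$, starting from $b=\beta/2$ and lowering $b$ by $\beta/(4n)$ at each step. The time integrals give $t^{n-1}/(n-1)!$, or at most $Pt^{n-2}/(n-2)!$ when $s_1<P$. Stirling's formula concludes.

(b) We have $e^{\lambda N(B)}f_0^\otimes(B)\le(eC_0)^ne^{-3\beta E/4}$, and the bound for $w_t$ follows from (a). In (3.2), replace the variable $u$ by the velocity $V$ of the orbit $Z$ at time $s$. By (3.1),
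$$\sum_{i,j}|u|\le2nN(A)\big(1+\sqrt I+|V|\big),\qquad E\ge I+|V|^2 .$$
Integrate in $V$ and use (a).

(c) For $0\le b\le\lambda$ and $\eta>0$, part (b) gives
$$\int e^{bN(A\cup B)}K_s(A,dB)\le C\alpha\eta^{-1}e^{(b+\eta)N(A)} .$$
Use this $k$ times with $\eta=\lambda/k$. The result is at most $(C\alpha tk/\lambda)^ke^{\lambda N(A)}/k!$. ∎

We can therefore define
$$p=\sum_{k\ge0}(-\mathcal K)^k1,\qquad \rho_t(dB)=p_t(B)\,w_t(dB),$$
$$f(t,z)=\int\chi(\theta)\sum_{j\in B}f_0^\otimes(B)\,p_t(B)\,d\theta.\tag{3.3}$$
In the $j$-th term of (3.3), $B$ is placed so that $z_j(t)=z$. We define $g(t,z)$ by the same formula, keeping only dormant $j$. Thus $\int\varphi f(t)\,dz=\rho_t\big(\sum_j\varphi(z_j(t))\big)$.

For a path $i$, put
$$\gamma_i(s)=\begin{cases}\alpha\nu[f-g](s,z_i(s))&\text{if $i$ is dormant at time $s$,}\\ \alpha\nu[f](s,z_i(s))&\text{otherwise.}\end{cases}$$

**Proposition 2.** *We have $p_t(A\cup A')=p_t(A)p_t(A')$ and*
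$$p_t(A)=\exp\Big(-\sum_{i\in A}\int_0^t\gamma_i(s)\,ds\Big).\tag{3.4}$$
*Moreover, $0\le g\le f\le Ce^{-\beta\|z\|^2/2}$.*

*Proof.* Put $a_k=\mathcal K^k1$. By (3.2), $K_s(A\cup A',\cdot)=K_s(A,\cdot)+K_s(A',\cdot)$. Differentiating in $t$ and using induction on $k$, we obtain
$$a_k(A\cup A')=\sum_{l=0}^ka_l(A)\,a_{k-l}(A').$$
Hence $p$ is multiplicative. The identity $p=1-\mathcal Kp$ becomes
$$\partial_tp_t(A)=-p_t(A)\int p_t(B)K_t(A,dB).$$
By (3.2) and (3.3), the last integral equals $\sum_{i\in A}\gamma_i(t)$. This proves (3.4).

In particular $p>0$, so $0\le g\le f$, and then $p\le1$. In (3.3) we have $E\ge\|z\|^2$ and $E\ge I$. Lemma 1(a) gives the Gaussian bound. ∎

### 3.3 Existence via the adjoint equation

Write $B\vee B'$ for the cluster obtained by merging $B$ and $B'$ with the parameters appearing in (3.2).

**Lemma 2.** *Let $\Phi_s(B)$ be invariant under relabelling, and absolutely continuous in $s$ when $B$ evolves without further mergers. Suppose that $\Phi$ and its derivative $\dot\Phi$ are bounded by a power of $N(B)$. Then $\rho_s(\Phi_s)$ is absolutely continuous, with derivative*
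$$\rho_s(\dot\Phi_s)+\frac12\iint\big[\Phi_s(B\vee B')-\Phi_s(B)-\Phi_s(B')\big]\,p_s(B')K_s(B,dB')\,\rho_s(dB).\tag{3.5}$$

*Proof.* Splitting a scheme at its last merger gives, for symmetric $\Psi$,
$$w_t(\Psi)=\int\Psi(\{z\})f_0(z)\,dz+\frac12\int_0^t\!\!\iint\Psi(B\vee B')K_s(B,dB')\,w_s(dB)\,ds,\tag{3.6}$$
all clusters being continued without mergers up to time $t$.

Take $\Psi=p_t\Phi_t$. Write it as its value at the last merger, or at time $0$ for a single particle, plus the time integral of $p(\dot\Phi-\Phi\sum_i\gamma_i)$. At the merger, $p_s(B\vee B')=p_s(B)p_s(B')$. The time integrals recombine by (3.6).

Finally, $\sum_{i\in B}\gamma_i=\int p_s(B')K_s(B,dB')$, and the measure $K_s(B,dB')w_s(dB)$ is symmetric under the exchange of $B$ and $B'$. This gives (3.5). Lemma 1 justifies the exchanges of integrals. ∎

One consequence will be used repeatedly. Suppose that $\Phi$ is a sum of bounded terms, each attached to a particle or a collision and determined by the history of the particles involved up to time $t$. Then (3.5) vanishes after time $t$, so
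$$\rho_T(\Phi)=\rho_t(\Phi).\tag{3.7}$$
In particular, $\int f(t)\,dz=1$.

**Proposition 3.** *The pair $(f,g)$ solves (1.3).*

*Proof.* Define a measure $m$ on $[0,T]\times\Gamma$ by $m(\psi)=\rho_T\big(\sum\psi(s,c)\big)$. The sum runs over all collisions of the cluster, each counted once from the point of view of each of its two particles. A cluster has at most $2n(1+T/P)$ such terms.

*Step 1: mergers.* Apply Lemma 2 to the sum of $\psi$ over the mergers that have occurred up to time $s$. By (3.2) and (3.3), mergers contribute $\alpha(ff_*-gg_*)\,ds\,dc$ to $m$.

*Step 2: survival.* We attach *marks* $e$ to a cluster. A mark has a starting time $s_e$, an end time $t_e\le T$, a set $J_e$ of one or two particles, and a bounded weight $\psi_e$. All of these are determined by the history of the particles involved up to time $s_e$. We use three kinds of marks:

- $s_e=0$, $t_e=P$, and $J_e$ is one particle;
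- $s_e$ is a collision time, $t_e=s_e+P$, and $J_e$ consists of one or both of the colliding particles;
- a particle becomes dormant at $s_e$, $J_e$ is this particle, and $t_e$ is a fixed later time.

In each case, unless they are hit, the particles of $J_e$ keep their orbits and their dormant or non-dormant status during $(s_e,t_e)$. Along these orbits, solve the adjoint equation
$$\dot q_e=\Big(\sum_{i\in J_e}\gamma_i\Big)q_e,\qquad q_e(t_e)=1 .$$
Set
$$\Phi_s=\sum_{e:\,s_e\le s}\psi_e\Big[\mathbf 1\{J_e\text{ is not hit in }(s_e,s\wedge t_e]\}\,q_e(s\wedge t_e)-q_e(s_e)\Big].$$
New marks enter with value zero, so Lemma 2 applies. A merger cancels the indicator of each running mark that contains one of the two particles hit. The rate at which $i$ is hit in (3.5) is $\gamma_i$, so the two terms of (3.5) cancel. Therefore $\rho_T(\Phi_T)=0$, that is,
$$\rho_T\Big(\sum_e\psi_e\mathbf 1\{J_e\text{ is not hit in }(s_e,t_e]\}\Big)=\rho_T\Big(\sum_e\psi_eq_e(s_e)\Big).\tag{3.8}$$

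*Step 3: the equation for $F$.* Use (3.8) with marks of the second kind containing both particles. It shows that the recollision part of $m$ is the image of $m$ under $(s,c)\mapsto(s+P,R\mathcal Cc)$, multiplied by $\sigma\sigma_*$. With Step 1, and by induction over intervals of length $P$, we get $m=\alpha F\,ds\,dc$, where $F$ satisfies the second line of (1.3).

*Step 4: the equation for $g$.* A particle becomes dormant in one of two ways.

- It is not hit during $(0,P]$. By (3.7) and (3.8), this contributes the density $\sigma(P,z)f_0(Rz)$ at time $P$.
- It is not hit during a time $P$ after a collision, while its partner is. Subtracting the two-particle version of (3.8) from the one-particle version gives the source $\alpha\sigma\langle(1-\sigma_*)G\rangle$.

Marks of the third kind show that it then remains dormant with the factor $\exp(-\alpha\int\nu[f-g])$ along its orbit. This is Duhamel's formula for the third line of (1.3).

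*Step 5: the equation for $f$.* For a bounded $\varphi$, the quantity $\varphi(S_{t-s}z_j(s))$ changes only at collisions. Sum its jumps over $j$, integrate against $\rho_T$, and use (3.7):
$$\int\varphi f(t)\,dz=\int(\varphi\circ S_t)f_0\,dz+\alpha\int_0^t\!\!\int_\Gamma F\,\big[\varphi(S_{t-s}(x,v'))-\varphi(S_{t-s}(x,v))\big]\,dc\,ds .$$
Changing variables by $\mathcal C$ in the gain term gives the first line of (1.3). ∎

**Remark 2.** Sections 3.1–3.3 remain valid for any $\Omega$ if $P$ is replaced by $\infty$, that is, if dormancy and recollisions are suppressed. They then provide the unique solution $f^{\rm B}$ of (1.2) on $[0,c_0/\alpha]$, with $f^{\rm B}\le Ce^{-\beta\|z\|^2/2}$.

### 3.4 Comparison with the Boltzmann equation

*Proof of Theorem 2.* (i) After time $P$, two particles that have never collided are both dormant. Hence every scheme of size $n\ge2$ with $\chi=1$ has $s_1<P$. Lemma 1(a) gives
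$$\rho_t(n\mathbf 1_{n\ge2})\le C\alpha.\tag{3.9}$$
Put $f^0_t=f_0\circ S_{-t}$. The contribution of single particles to $f(t)$ is bounded by $f^0_t$, and both $f(t)$ and $f_t^0$ have mass one. Thus $\|f(t)-f^0_t\|_{L^1}\le2\rho_t(n\mathbf 1_{n\ge2})$. The statement on the particle system is proved at the end of Section 4.

(ii) Constants may now depend on $r$ and $f_0$. Equation (1.2) and the Gaussian bound give
$$|f^{\rm B}(t)-f_t^0|\le C\alpha t\,e^{-\beta\|z\|^2/4}.\tag{3.10}$$
Take $\varphi=\|z\|^2$ if $r<1$ and $\varphi=\log f_0$ if $r=1$. In both cases $|\varphi|\le C(1+\|z\|^2)$. With $\varphi_t=\varphi\circ S_{-t}$, equations (1.2) and (3.10) give
$$\int\varphi_t\,(f^{\rm B}(t)-f^0_t)\,dz=\alpha\int_0^tq(s)\,ds+O(\alpha^2t^2),\qquad q(s)=\int\varphi_s\,Q(f_s^0,f_s^0)\,dz .$$

The function $q$ is continuous. It is $P$-periodic because $Q$ commutes with $R$. We have $q\le0$ and $q(0)<0$. For $r<1$ this is the dissipation of energy. For $r=1$ it is Boltzmann's inequality $\int Q(h,h)\log h\,dv\le0$, with equality only for Maxwellians [CIP].

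The mean $\bar q$ of $q$ is therefore negative. At $t=c_1/\alpha$ the right-hand side equals $c_1\bar q+O(\alpha)+O(c_1^2)$. Fix $c_1$ small. For small $\alpha$, this is below $c_1\bar q/2$.

By (3.10), large values of $\|z\|$ contribute uniformly little to the integral. Hence $\|f^{\rm B}(t)-f_t^0\|_{L^1}$ is bounded below independently of $\alpha$. Together with (i), this proves (ii). ∎

## 4 Rigorous derivation via weak convergence

### 4.1 Technical preliminaries

For $\varepsilon>0$ we allow the paths of a family to end, and to change orbit at a closed countable set of times. Two families *touch* at time $s$ if two present particles, one from each, are at distance at most $\varepsilon$. Section 5 shows that the flow is global, commutes with translations, and satisfies (3.1). It is also *local*: groups that do not touch evolve as they would alone.

**Lemma 3 (First contact).** *(a) Let $A,B$ be families. Given $i\in A$, $j\in B$ and $(s,\omega,u)$, let $\zeta$ be the translation of $B$ for which $z_i(s)-z_j(s)=(\varepsilon\omega,u)$. For every $h\ge0$,*
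$$\int h(\zeta)\mathbf 1\{A\text{ and }B+\zeta\text{ first touch in }(0,t]\}\,d\zeta=\varepsilon^{d-1}\sum_{i,j}\int_0^t\!\!\iint h(\zeta)\,\chi'_\varepsilon\,(u\cdot\omega)_-\,d\omega\,du\,ds .$$
*Here $\chi'_\varepsilon$ indicates that $s$ is the first touching time and that $(i,j)$ is the first pair touching at $s$, for a fixed ordering of the pairs.*

*(b) Fix a family $A$, possibly empty. For almost every finite initial configuration, the following holds at all times $s>0$ up to and including the first touch with $A$. Among $A$ and the clusters formed during $[0,s)$, at most one pair touches at time $s$.*

The proof is given in Section 5.

Given a scheme $\theta$, we construct a group $B^\varepsilon(\theta,Z)$ of spheres as in Section 3.2, with two changes. The components evolve by the true flow, and at step $k$ we impose $z_{i_k}-z_{j_k}=(\varepsilon\omega_k,u_k)$. We set $\chi_\varepsilon(\theta)=1$ if at every step the two particles are present and $\chi'_\varepsilon=1$. Otherwise we set $\chi_\varepsilon(\theta)=0$.

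Define $w_t^\varepsilon$, $K_s^\varepsilon$ and $\mathcal K^\varepsilon$ as before, using $B^\varepsilon$, $\chi_\varepsilon$, $\chi'_\varepsilon$ and the contact condition $(\varepsilon\omega,u)$. The proof of Lemma 1 used only translations and (3.1). Therefore **Lemma 1 holds for these objects, uniformly in $\varepsilon$**.

We write $A^\varepsilon\to A$ on $[0,t]$ if, for small $\varepsilon$, no path ends, corresponding paths have the same number of flights, and their orbits and switching times converge. We call $A$ *simple* if the orbits of all its flights are distinct.

**Lemma 4 (Convergence of trajectories).** *(a) For almost every scheme $\theta$ on $[0,t]$, we have $\chi_\varepsilon(\theta)\to\chi(\theta)$. If $\chi(\theta)=1$, then $B^\varepsilon(\theta,Z)\to B(\theta,Z)$, and the limit is simple.*

*(b) Let $A^\varepsilon\to A$ with $A$ simple. For almost every $(s,\theta,i,j,\omega,u)$ with $\chi(\theta)=1$, we have $\chi_\varepsilon'\to\chi'$ and $A^\varepsilon\cup B^\varepsilon\to A\cup B$ on $[0,s]$. The family $A\cup B$ is simple.*

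The proof is postponed to the appendix.

### 4.2 Rewriting the observables as a series

Let $p_t^\varepsilon(A)$ be the probability that the gas does not touch the family $A$ during $[0,t]$. The family $A$ exerts no force on the gas.

**Proposition 4.** *Let $\Phi$ be symmetric, with $|\Phi(B)|$ bounded by a power of $\#B$. Summing over the clusters of the gas on $[0,t]$, we have*
$$\mathbb E\sum_B\Phi(B)=\mu\int\Phi\,p_t^\varepsilon\,dw_t^\varepsilon,\tag{4.1}$$
$$\mathbb E\sum_{B\ne B'}\Phi(B)\Phi(B')=\mu^2\iint\mathbf 1\{B,B'\text{ do not touch}\}\,\Phi(B)\Phi(B')\,p_t^\varepsilon(B\cup B')\,w_t^\varepsilon(dB)\,w_t^\varepsilon(dB').\tag{4.2}$$
*Moreover,*
$$p^\varepsilon=p_0^\varepsilon-\mathcal K^\varepsilon p^\varepsilon,\qquad 0\le1-p_0^\varepsilon(A)\le C\alpha\varepsilon\,\#A.\tag{4.3}$$

*Proof.* Let $\Xi$ be the initial configuration. Expanding the Poisson law in Definition 2 gives
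$$\mathbb E\sum_{B\subset\Xi,\ \#B=n}h(B,\Xi\setminus B)=\frac{\mu^n}{n!}\int f_0^\otimes(B)\,\mathbb E\big[h(B,\Xi)\mathbf 1\{B\cup\Xi\text{ has no overlap}\}\big]\,dz_1\cdots dz_n.\tag{4.4}$$
With $n=1$, this bounds the intensity of $\Xi$ by $\mu f_0$. The estimate on $p^\varepsilon_0$ follows.

Next consider $n$ spheres that, evolving alone, form one cluster on $[0,t]$. By Lemma 3(b), for almost all initial data their components join two at a time, at distinct times. Apply Lemma 3(a) to the last two components, and continue by induction. The change of variables from their centres $(Z',Z'')$ to $(Z,Z'-Z'')$ has Jacobian one, and each step produces a factor $\mu\varepsilon^{d-1}=\alpha$. Consequently,
$$\frac{\mu^{n-1}}{n!}\int\Phi(B)\mathbf 1\{B\text{ is a cluster on }[0,t]\}f_0^\otimes(B)\,dz_1\cdots dz_n=\int_{\#B=n}\Phi\,dw_t^\varepsilon.\tag{4.5}$$

By locality, $B\subset\Xi$ is a cluster of the gas exactly when $B$ is a cluster on its own and $\Xi\setminus B$, evolving alone, does not touch it. Thus (4.4) and (4.5) give (4.1). The same argument applied to two subsets gives (4.2).

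Finally, $p_0^\varepsilon(A)-p_t^\varepsilon(A)$ is the probability that the gas first touches $A$ in $(0,t]$. By Lemma 3(b) and locality, this event coincides almost surely with the existence of a subset $B\subset\Xi$, necessarily unique, such that:

- $B$, evolving alone, first touches $A$ at some time $s\in(0,t]$;
- $B$ is a cluster on $[0,s]$;
- $\Xi\setminus B$, evolving alone, touches neither $A$ nor $B$ during $[0,s]$.

Sum over $B$ by (4.4). The last condition gives the factor $p_s^\varepsilon(A\cup B)$. Use (4.5), and then Lemma 3(a) for the variable $Z$. The result is $(\mathcal K^\varepsilon p^\varepsilon)_t(A)$. ∎

### 4.3 Comparing the microscopic series with its limit

**Proposition 5.** *If $A^\varepsilon\to A$ on $[0,t]$ and $A$ is simple, then $p_t^\varepsilon(A^\varepsilon)\to p_t(A)$.*

*Proof.* Iterate (4.3). Since $0\le p^\varepsilon\le1$, Lemma 1(c) gives
$$\Big|p^\varepsilon-\sum_{k<m}(-\mathcal K^\varepsilon)^kp_0^\varepsilon\Big|\le2^{-m}e^{\lambda N}.$$
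It suffices to prove that $((\mathcal K^\varepsilon)^kp_0^\varepsilon)_t(A^\varepsilon)\to(\mathcal K^k1)_t(A)$ for every $k$ and all such families. The case $k=0$ is contained in (4.3).

For the induction step, the integrand defining $\mathcal K^\varepsilon$ converges almost everywhere. This follows from Lemma 4, the continuity of $f_0$, and the induction hypothesis applied to $A^\varepsilon\cup B^\varepsilon$. By Lemma 1(b,c), large values of $n=\#B$ contribute uniformly little.

For fixed $n$, (3.1) gives
$$|u_l|^2\le2E\quad(1\le l<n),\qquad |u|^2\le2\big(N(A^\varepsilon)+E\big).$$
The weight $e^{\lambda N(B^\varepsilon)}f_0^\otimes(B^\varepsilon)$ is therefore bounded by a Gaussian in $(u,u_1,\dots,u_{n-1})$ that does not depend on $\varepsilon$. Dominated convergence applies. ∎

*Proof of Theorem 1.* Existence and uniqueness are Propositions 3 and 1. Put $\Phi(B)=\sum_j\varphi(z_j(t))$, the sum running over the present particles.

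The domination used above applies also to $w^\varepsilon_t$, since $\|Z\|^2\le E$. By (4.1), Lemma 4(a) and Proposition 5,
$$\mathbb E\,\pi_t^\varepsilon(\varphi)\to\rho_t(\Phi)=\int\varphi f(t)\,dz .$$

In $\mathbb E\,\pi_t^\varepsilon(\varphi)^2$, pairs of particles in the same cluster contribute $O(\mu^{-1})$, by (4.1). The other pairs are given by (4.2).

The orbits whose position vanishes at some time form a set of dimension $d+1<2d$. Hence, for almost every $(B,B')$, no orbit of $B$ ever has the same position as an orbit of $B'$. For such a pair, $B\cup B'$ is simple, and the microscopic clusters do not touch for small $\varepsilon$. Propositions 5 and 2 then give
$$p_t^\varepsilon(B^\varepsilon\cup B'^\varepsilon)\to p_t(B)\,p_t(B').$$
Thus $\mathbb E\,\pi_t^\varepsilon(\varphi)^2\to\rho_t(\Phi)^2$, which proves convergence in mean square.

The expected initial number of particles is at most $\mu$. Taking $\varphi=1$ shows that only $o(\mu)$ of them are withdrawn. ∎

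Taking $\Phi=\mathbf 1_{n=1}$ in (4.1) and using (3.9) shows that the expected number of particles with no contact is at least $(1-C\alpha-o(1))\mu$. This completes the proof of Theorem 2(i).

## 5 Well-posedness of the dynamics of the particle system

**Proposition 6.** *Definition 1 gives a global motion for every finite configuration without overlap. Its contact times form a closed countable set. The motion commutes with translations, satisfies (3.1), and is local.*

*Proof.* After the rules have been applied at a contact time, every remaining contact is isolated and strictly outgoing. The next contact therefore occurs after a positive time.

If contacts accumulate at $t_*$, at least two spheres are removed. The others follow fixed orbits just before $t_*$, so the construction can be resumed. There are only finitely many such accumulation times, and the motion is global.

The rules involve only differences of positions and velocities, so they commute with translations. Neither a collision nor a withdrawal increases the energy. Applying this to the group and to its translate by $-Z$ gives (3.1).

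Finally, the rule applied to a sphere involves only the spheres connected to it by contacts. Locality follows by induction over the well-ordered set of contact times. ∎

*Proof of Lemma 3.* (a) On a time interval where $i$ and $j$ follow fixed orbits, their relative orbit is $S_{-s}(\varepsilon\omega,u)$. The flow preserves volume, so the Jacobian of this parametrization is the flux $\varepsilon^{d-1}|u\cdot\omega|$ through $\{|x|=\varepsilon\}$. A first touch has $u\cdot\omega\le0$, and the factor $\chi'_\varepsilon$ makes the parametrization injective.

The remaining times are countable. A first touch at any prescribed positive time confines $\zeta$ to a null set. This proves (a).

(b) Suppose that two different pairs of groups touch at time $s$. Among these groups there is one, different from $A$, that belongs to only one of the two pairs. Translating it leaves the first touching time of the other pair unchanged. By (a), the two times agree only for a null set of translations. There are finitely many choices of the groups, so (b) follows. ∎

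## 6 Conclusion

On Lanford's time scale, the Boltzmann–Grad limit of hard spheres in a harmonic trap, and of charged discs in a magnetic field, is governed by (1.3). When the free motion refocuses, the empirical measure still has a deterministic limit, but colliding particles are correlated. For weak collisions, only a fraction $O(\alpha)$ of the particles collide during a time in which the Boltzmann equation predicts a change of order one.

We leave open the derivation for longer times, the existence of an $H$-theorem for (1.3), and the crossover when the frequencies are detuned by an amount of order $\varepsilon$.

## Appendix A. Proof of the geometrical Lemma 4

Let $X_t(\zeta)$ be the position of the orbit $\zeta$ at time $t$. Let $[s,y]$ be the orbit whose state at time $s$ is $(0,y)$. Then
$$X_t([s,y])=M(t-s)y,\qquad M(\tau)=\Omega^{-1}\sin(\Omega\tau).$$
Two orbits *cross* if they have the same position at some time in $[0,T]$.

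### A.1 Crossings of orbits

**Lemma A1.** *(a) If no coordinate of $y$ vanishes, then $X_t([s,y])=0$ exactly when $t\in s+P\mathbb Z$.*

*(b) Let $\eta\ne0$ be an orbit. For every $s$ outside a discrete set, and for almost every $y$, the position of $\eta+[s,y]$ does not vanish on $[0,T]$.*

*Proof.* Part (a) is the definition of $P$. For (b), take $s$ with $X_s(\eta)\ne0$; by analyticity, this excludes only a discrete set. Consider the equation $X_t(\eta)+M(t-s)y=0$.

The times at which $M(t-s)$ is invertible confine $y$ to a finite union of smooth curves, which is null because $d\ge2$. The other times in $[0,T]$ are finite in number. At such a time, if $M(t-s)\neq0$, then $y$ is confined to a hyperplane. If $M(t-s)=0$, then $|X_t(\eta)|=|X_s(\eta)|\ne0$, and there is no solution. ∎

**Lemma A2.** *Let $u^{(m)}$ be the relative velocity in $\mathcal C^mc$. For almost every $(u,\omega)$, the vectors $\pm u^{(m)}$, $m\ge0$, are all distinct. If $y(u,\omega)$ is the difference of two of them, the preimage under $y$ of a null set is null.*

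*Proof.* The normal relative velocity in $\mathcal C^mc$ equals $r^m\,u\cdot\omega\ne0$. For $r<1$, the norms $|u^{(m)}|$ are therefore positive and strictly decreasing.

For $r=1$, the map $\mathcal C$ preserves $|u|$, $u\cdot\omega$ and $u\wedge\omega$. It thus rotates $(u,\omega)$ in their plane by the same angle at each iteration. This angle is $\pi-2\vartheta$, where $\vartheta$ is the angle between $-u$ and $\omega$, and it is almost always an irrational multiple of $\pi$.

Finally, $y(aOu,O\omega)=aOy(u,\omega)$ for $a>0$ and $O\in SO(d)$. Since $y\neq0$ almost everywhere, integration over $a$ and $O$ proves the last assertion. ∎

### A.2 Almost every scheme is regular

Continue a cluster of point particles up to time $T$ without further mergers. Label its orbits by particle and flight. The *site* $k$ consists of the two incoming orbits at the $k$-th merger, together with the outgoing orbits of this merger and of its recollisions.

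We call the cluster *regular* if its orbits are distinct, and if two of them cross only when they belong to a common site $k$, and then only at times in $s_k+P\mathbb Z$.

**Lemma A3.** *(a) Almost every scheme is regular.*

*(b) Let $\mathcal A$ be a finite set of distinct orbits and let $\zeta_0\in\mathcal A$. Fix the label of an orbit $\xi_0$ of $B$, and place $B$ so that $\zeta_0-\xi_0=[s,u]$. For almost every $(\theta,s,u)$, the only crossing between $\mathcal A$ and $B$ is that of $\zeta_0$ and $\xi_0$, and it occurs only at times in $s+P\mathbb Z$.*

*Proof.* We use induction on the size. Part (a) is trivial for $n=1$.

*Part (a) for size $n$ implies (b) for size $n$.* For another pair $(\zeta,\xi)$ we have
$$\zeta-\xi=\eta+[s,u],\qquad \eta=(\zeta-\zeta_0)-(\xi-\xi_0),$$
and $\eta$ depends only on $\theta$. If $\xi=\xi_0$, then $\eta\neq0$. Otherwise $\xi-\xi_0\ne0$ by regularity. Multiplying all the $u_k$ by $a>0$ multiplies $\xi-\xi_0$ by $a$, so at most one value of $a$ gives $\eta=0$. Thus $\eta\ne0$ for almost every $\theta$, and Lemma A1 gives (b).

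*Parts (a) and (b) for smaller sizes imply (a).* Split the scheme at its last merger. This merger has parameters $(s,\omega,u)$ and joins an orbit $\zeta_0$ of a component $B'$ to an orbit $\xi_0$ of a component $B''$. There are finitely many choices of labels for these orbits. Every orbit of the cluster is an orbit of $B'$ or $B''$ continued alone, or a new orbit of the last site.

Pairs of old orbits are covered by the induction hypothesis. Since $S_P=R$ commutes with $\mathcal C$, the orbits of the last site are
$$\tfrac12(\zeta_0+\xi_0)\pm\tfrac12[s,u^{(m)}].$$
By Lemmas A2 and A1(a), for almost every $(u,\omega)$ they are distinct and cross each other only on $s+P\mathbb Z$.

It remains to compare a new orbit with an old orbit outside this site. Their difference is
$$\zeta_0-\zeta+\tfrac12[s,\pm u^{(m)}-u]\qquad\text{or}\qquad\xi_0-\xi+\tfrac12[s,\pm u^{(m)}+u],$$
with $m\ge1$, and with $\zeta\ne\zeta_0$ in $B'$ or $\xi\ne\xi_0$ in $B''$. Lemmas A1(b) and A2 exclude a crossing for almost every $(s,u,\omega)$. ∎

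### A.3 Convergence of the trajectories

Consider two orbits with relative state $(\varepsilon\omega,u)$ at time $s$. Suppose that $(\omega,u)$ converges as $\varepsilon\to0$, and that in the limit $u\cdot\omega$ and all coordinates of $u$ are nonzero. Their relative position at time $s+\tau$ is
$$Y(\tau)=\varepsilon\cos(\Omega\tau)\,\omega+M(\tau)u .$$
On bounded intervals, $|Y(\tau)|\ge c\operatorname{dist}(\tau,P\mathbb Z)-\varepsilon$ for some $c>0$. For bounded $a$ and $m$,
$$\varepsilon^{-1}Y(mP+\varepsilon a)=R^m(\omega+au)+o(1)$$
in $C^1$ with respect to $a$. The line $a\mapsto\omega+au$ crosses the unit sphere transversally, at $\omega$ and at $\omega-2(u\cdot\omega)u/|u|^2$. We obtain two facts.

- **(F1)** If the pair is outgoing and both particles keep their orbits, their next contact occurs at time $s+P+O(\varepsilon)$. Its data converge to those prescribed by the recollision rule.
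- **(F2)** If the pair is incoming, the two orbits touch near each time $s-mP$, $m\ge1$, and at no other earlier time.

For $P=\infty$, these facts mean that there is no other contact on $[0,T]$.

*Proof of Lemma 4.* We take parameters for which Lemma A3 applies, both to the scheme and to all its components. We also require that the times $0$, $t$ and $s_k$ be distinct modulo $P$. In part (b), we require that $s$ differ modulo $P$ from $0$ and from all switching times of $A$ and $B$. These conditions remove a null set.

First suppose that two families converge, and place them in contact at time $s$ through the particles $i,j$. The translation used converges. By Lemma A3(b), all pairs of orbits other than the current orbits of $i$ and $j$ stay at a distance bounded below, so they do not touch for small $\varepsilon$.

By (F2), the remaining pair produces an earlier touch exactly when both particles already follow these orbits near time $s-P>0$. This means that both are dormant. Hence $\chi'_\varepsilon\to\chi'$, and the union is simple. This proves (b) once (a) is known for $B$.

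We prove (a) by induction over the mergers. The preceding argument shows that the admissibility of each merger converges. In particular, if a merger is forbidden in the limit, then $\chi_\varepsilon=0$ for small $\varepsilon$.

After an admissible merger, follow the finitely many collisions of the limiting cluster in chronological order. By regularity, two spheres can be close only near a time in $s_k+P\mathbb Z$, and only if both follow orbits of site $k$. Such orbits are followed only by $i_k$ and $j_k$, so no third sphere takes part.

After time $s_k$, both particles are on orbits of site $k$ exactly as long as neither has been hit again. In that case (F1) gives the prescribed recollision, with converging time and data. All these collisions are binary and non-grazing, so no sphere is withdrawn, and the outgoing orbits converge. This proves (a). ∎
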